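\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\En}{\mathcal{E}_\eps}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title{Gaussian Approximations for the Low-Density Electron Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the ground state energy per particle of quantum jellium in the thermodynamic limit, for large Wigner--Seitz radius $r_s$. In 1938 Wigner predicted an expansion of the form $e_0r_s^{-1}+e_1r_s^{-3/2}+o(r_s^{-3/2})$. We prove it with no assumption on the classical minimizers. The proof rests on a Gaussian approximation whose error per particle is uniform in the number of particles. A $\Gamma$-limit identifies $e_1$ as the least zero-point energy of a classical ground state. This coefficient is independent of spin and statistics, and $\sqrt3/2\le e_1<1.441$ in Hartree units. We also show that the rescaled momentum distribution is asymptotically a Gaussian mixture. If classical jellium crystallizes, then $e_1$ is the usual phonon integral of the crystal. In dimensions $8$ and $24$ we obtain this formula unconditionally.
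\end{abstract}

\section{Introduction}

The subject of this paper is the ground state of jellium, a gas of electrons in a uniform neutralizing background, at low density. The potential energy then dominates, and the law of the positions concentrates near classical minimizers. It is common practice to replace this law by a Gaussian centred at a crystal. In the thermodynamic limit the replacement has lacked a justification, because the dimension of the configuration space diverges and the classical minimizers are unknown. We justify Gaussian approximation in two steps: (i) we bound its error uniformly in the number of particles; (ii) we compute the low-density limit of the resulting variational problem. The outcome is the second term of Wigner's expansion.

\subsection{Background and Overview}

Let $e_{\rm jel}(r_s)$ be the ground state energy per particle of three-dimensional jellium at density $3/(4\pi r_s^3)$, in Hartree units. Wigner \cite{W34,W38} argued that for large $r_s$ the electrons oscillate about the sites of a body-centred cubic lattice, and that
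\begin{equation}\label{eq:wigner}
e_{\rm jel}(r_s)=\frac{e_0}{r_s}+\frac{e_1}{r_s^{3/2}}+o\big(r_s^{-3/2}\big),\qquad r_s\to\infty .
\end{equation}
Treating the oscillations as independent gives $e_1=3/2$. The phonon calculations of Coldwell-Horsfall and Maradudin \cite{CM} and Carr \cite{Carr} give $e_1\approx1.33$. The form \eqref{eq:wigner} is built into standard parametrizations of the local density approximation \cite{PW}.

On the rigorous side, Lieb and Narnhofer \cite{LN} proved that the thermodynamic limit exists, and Graf and Solovej \cite{GS} obtained a two-term expansion at high density. At low density the leading term is the classical energy; see Lewin, Lieb and Seiringer \cite{LLS1,LLS2} for the uniform electron gas, whose energy was recently shown by Csirik \cite{Cs} to equal that of jellium. Smearing each particle of a classical minimizer shows that the correction is $O(r_s^{-3/2})$. We know of no earlier proof that the coefficient $e_1$ exists. The apparent obstacle is the classical crystallization conjecture, which is open in three dimensions \cite{Lew22}. One cannot exclude exponentially many competing local minima, or minima with very soft modes.

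Our starting point is the method of Lu, Stuart and Weber \cite{LSW} for concentrating measures in a fixed dimension. They minimize a Kullback--Leibler divergence jointly over the mean and the rescaled covariance of a Gaussian $\mathcal N(m,\eps\Sigma)$. Their $\Gamma$-limit has a local part, which ties $\Sigma$ to the Hessian of the potential, and a global part, which chooses between its minimizers. The quantum energy has the same structure as their divergence, with Fisher information in place of entropy, and we show that the same splitting holds. To reach the thermodynamic limit we make further use of the minimization over the mean. Translations do not change Fisher information. A state which is optimal among \emph{all} localized states, wherever they are centred, therefore minimizes the potential energy among its translates. This forces the Hessian to be almost nonnegative on its support, uniformly in the dimension.

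\subsection{Main Contributions}

We work with the Coulomb interaction in any dimension $d\ge3$, and prove the following.
\begin{itemize}
\item The harmonic approximation of the ground state energy is valid uniformly in the number of particles (Theorem \ref{thm:finite}).
\item The expansion \eqref{eq:wigner} holds. Its coefficient $e_1$ is the least zero-point energy of a classical ground state, and quantum ground states select the classical ones which attain it (Theorem \ref{thm:gamma} and Corollary \ref{cor:main}).
\item The rescaled momentum distribution is asymptotically a Gaussian mixture (Theorem \ref{thm:normal}).
\item For $d=3$ one has $\sqrt3/2\le e_1<1.441$, so the value $3/2$ is not correct (Theorem \ref{thm:bounds}). For $d=8$ and $d=24$, $e_1$ is the phonon integral of the $E_8$ and the Leech lattice (Theorem \ref{thm:824}).
\end{itemize}
All of these results are unconditional. We do not determine the numerical value of $e_0$ or $e_1$ in three dimensions. We do show that $e_1$ is the constant computed in \cite{CM,Carr} if \emph{classical} jellium crystallizes on the body-centred cubic lattice (Proposition \ref{prop:lattice}). No further hypothesis on the quantum problem is needed.

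\subsection{Structure}

Section \ref{sec:setup} introduces the model and its classical ground states. Section \ref{sec:gauss} treats finitely many particles, and Section \ref{sec:limit} the thermodynamic and low-density limits. Section \ref{sec:app} contains the results on momenta and on the value of $e_1$, and a comparison with earlier work. Section \ref{sec:concl} lists some remaining questions.

\section{Set-Up}\label{sec:setup}

\subsection{The Jellium Energy}

Fix $d\ge3$ and set
\[
g(x)=\frac1{(d-2)|x|^{d-2}},\qquad \kappa=|S^{d-1}|,\qquad \rho=\frac d\kappa .
\]
Then $-\Delta g=\kappa\delta_0$, and a unit ball of density $\rho$ has charge one. We also write $g(r)$ for the value at $|x|=r$. By Newton's theorem, the mean of $g(x+z)$ over $|z|=r$ is $\min\{g(x),g(r)\}$.

For $N$ particles the background fills $B=B(0,L)$, where $L=N^{1/d}$. For $X=(x_1,\dots,x_N)\in\R^{dN}$ let
\begin{equation}\label{eq:U}
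U(X)=U_N(X)=\sum_{i<j}g(x_i-x_j)+\frac12|X|^2-c_dN^{1+2/d},\qquad c_d=\frac{d^2}{2(d^2-4)} .
\end{equation}
The function
\[
\zeta_L(x)=\frac12|x|^2+\rho\,g*\one_{B}(x)-\frac{d}{2(d-2)}L^2
\]
is $C^{1,1}$ and vanishes on $B$. Outside $B$ it equals $\frac12|x|^2+L^dg(x)$ up to a constant. Hence $\zeta_L\ge\frac12(|x|-L)_+^2$ and $|D^2\zeta_L|\le C\one_{B^c}$. The self-energy of the background is $\frac{d}{d^2-4}L^{d+2}$, so
\begin{equation}\label{eq:Ujel}
U(X)=\sum_{i<j}g(x_i-x_j)-\rho\sum_i g*\one_B(x_i)+\frac{\rho^2}2\iint_{B\times B}g(x-y)\,dx\,dy+\sum_i\zeta_L(x_i).
\end{equation}
In particular $U$ is the usual jellium energy on $B^N$.

A \emph{state} is an $L^2$-normalized function $\Psi\in H^1(\R^{dN})$, possibly with spin components. Its energy is
\[
\En(\Psi)=\frac{\eps^2}{2}\int|\nabla\Psi|^2+\int U|\Psi|^2 .
\]
Fix Fermi or Bose statistics and a finite number of spin states. Let $\mathcal A_N$ be the set of states in $H^1_0(B^N)$ with that symmetry, and define
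\begin{equation}\label{eq:e}
e(\eps)=\liminf_{N\to\infty}\frac1N\inf_{\Psi\in\mathcal A_N}\En(\Psi),\qquad e_0=\liminf_{N\to\infty}\frac1N\min U_N .
\end{equation}
For electrons in $d=3$ the first lower limit is a limit \cite{LN} (see also \cite{Cs}); our proofs do not use this fact. Measuring lengths in units of $r_s$ gives
\[
e_{\rm jel}(r_s)=r_s^{-1}e(r_s^{-1/2}).
\]
Thus \eqref{eq:wigner} says that $e(\eps)=e_0+e_1\eps+o(\eps)$.

\subsection{Ewald Decomposition}

Let $p_t(x)=(4\pi t)^{-d/2}e^{-|x|^2/4t}$. We split $g=\kappa\int_0^\infty p_t\,dt$ as
\[
g=u_T+g_T,\qquad u_T=\kappa\int_0^Tp_t\,dt,\qquad g_T=p_T*g .
\]
Let $\sigma=\sum_i\delta_{x_i}-\rho\one_B$ be the total charge. For an even Schwartz function $f$ put
\[
q_X[f]=\frac1N\iint f(x-y)\,d\sigma(x)\,d\sigma(y),\qquad q_X(t)=q_X[p_t]=\frac1N\|p_{t/2}*\sigma\|_{L^2}^2 .
\]
The function $q_X(t)$ is nonnegative and nonincreasing. By \eqref{eq:Ujel},
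\begin{equation}\label{eq:ewald}
\frac{U(X)}N=\frac1N\sum_i\zeta_L(x_i)+\frac\kappa2\int_0^\infty\big(q_X(t)-p_t(0)\big)\,dt .
\end{equation}
The only negative contribution to $q_X(t)-p_t(0)$ is the cross term, which is at least $-2\rho$. Therefore
\begin{equation}\label{eq:minorant}
q_X(t)-p_t(0)\ge-\min\{2\rho,p_t(0)\}.
\end{equation}
The right side is integrable in $t$, so $U\ge-CN$. Averaging \eqref{eq:Ujel} over independent uniform points of $B$ gives $\min U\le0$. Hence $-\infty<e_0\le0$.

\subsection{Classical Ground States}

A configuration is \emph{$a$-separated} if all its pair distances are at least $a$. Let $\X_N$ be the set of $\frac35$-separated configurations of $N$ points. Lemma \ref{lem:stable} will show that it contains all minimizers of $U_N$.

We describe large configurations by their local statistics, as is customary for Coulomb gases \cite{RS}. Let $\Omega$ be the space of $\frac12$-separated sets $\omega\subset\R^d$ which contain $0$. Give it the topology generated by the maps $\omega\mapsto\sum_{x\in\omega}h(x)$, $h\in C_c^\infty(\R^d)$. Let $\M$ be the space of Borel measures on $\Omega$ of mass at most one, with the weak topology. Both spaces are compact and metrizable. For $X\in\R^{dN}$ put
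\[
X^\circ=\big\{x_i:\ |x_i-x_j|\ge\tfrac12\text{ for all }j\ne i\big\},\qquad P_X=\frac1N\sum_{x\in X^\circ}\delta_{X^\circ-x}\in\M .
\]
If $X\in\X_N$, then $P_X$ is the law of $X$ as seen from a uniformly chosen particle.

\begin{definition}
A \emph{minimizing sequence} is a sequence $X^k\in\X_{N_k}$ with $N_k\to\infty$ and $U(X^k)/N_k\to e_0$. It has \emph{limit} $P$ if $P_{X^k}\to P$. The set $\G$ of \emph{classical ground states} consists of all such limits.
\end{definition}

The set $\G$ is nonempty, consists of probability measures, and is closed by a diagonal argument.

\subsection{Notation}

Constants $C,c,\eps_0>0$ never depend on $N$ or $\eps$. They depend on $d$ and on any perturbation or test function under consideration. For a matrix $M$, we write $|M|$, $\|M\|$ and $\|M\|_1$ for the Frobenius, operator and trace norms, and $M_+$ for the positive part if $M$ is symmetric. Subscripts $ij$ denote $d\times d$ blocks. Expectation with respect to $|\Psi|^2$, summed over spin, is $\E^\Psi$. The quadratic Wasserstein distance is $W_2$, and $\hat f(\xi)=\int f(x)e^{-i\xi\cdot x}dx$.

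A \emph{cell of size $\ell$} is a cube $Q(Y,\ell)=Y+[-\ell,\ell]^{dN}$. On $Q(0,\ell)$ we set
\begin{equation}\label{eq:chi}
\chi(w)=\prod_{n=1}^{dN}\ell^{-1/2}\cos\frac{\pi w^n}{2\ell},\qquad\text{so that}\qquad\int\chi^2=1,\quad\int|\nabla\chi|^2=\frac{\pi^2dN}{4\ell^2},
\end{equation}
where $w^n$ are the scalar coordinates of $w$. We extend $\chi$ by zero.

We use four standard facts.
\begin{itemize}
\item Marginals of log-concave functions are log-concave (Pr\'ekopa; see \cite{BL}).
\item A probability density $e^{-S}$ on a convex set with $D^2S\ge M>0$ has covariance at most $M^{-1}$ (Brascamp--Lieb \cite{BL}).
\item The ordered eigenvalues of symmetric matrices satisfy $\sum_n(\lambda_n(M)-\lambda_n(M'))^2\le|M-M'|^2$ (Hoffman--Wielandt \cite{HW}).
\item For $M,M'\ge0$ one has $|\sqrt M-\sqrt{M'}|^2\le\|M-M'\|_1$ (Powers--St{\o}rmer \cite{PoSt}).
\end{itemize}

\section{Approximation by Gaussian States}\label{sec:gauss}

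In this section states live on all of $\R^{dN}$. If $\Psi$ is the square root of the density of $\nu=\mathcal N(m,\eps\Sigma)$, then
\[
\En(\Psi)=\E^\nu U+\frac\eps8\Tr\Sigma^{-1}.
\]
Replacing $U$ by its second order Taylor polynomial at $m$ and optimizing over $\Sigma$ leads to the quantities
\[
H(m)=D^2U(m),\qquad A(m)=\sqrt{H(m)_+},\qquad Z(m)=\frac12\Tr A(m).
\]
When $H(m)>0$, the best covariance is $\Sigma=\frac12A(m)^{-1}$, and the resulting value is $U(m)+\eps Z(m)$. The next theorem says that it only remains to optimize over the mean.

\begin{theorem}\label{thm:finite}
There are $C,\eps_0>0$, depending only on $d$, such that for all $N\ge1$ and $0<\eps\le\eps_0$,
\[
-CN\eps^{6/5}\le\inf_\Psi\En(\Psi)-\min_{m\in\X_N}\big(U(m)+\eps Z(m)\big)\le CN\eps^{4/3}.
\]
The infimum may be taken over all states, over bosonic states, or over fermionic states.
\end{theorem}

The optimal $m$ need not be near a minimizer of $U$. Indeed $Z$ is of order $N$, so it can compensate for an excess of order $N\eps$ in the potential energy. We prove the theorem through four lemmas, starting with two properties of the Hessian.

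\begin{lemma}\label{lem:hess}
{\rm(i)} Let $Q$ be a cell of size $\ell$ consisting of $\frac12$-separated configurations. For $X,X',X''\in Q$ and $w=X'-X$,
\[
\|H(X)-H(X')\|\le C\ell,\qquad |D^4U(X'')[w,w,w,w]|\le CN\ell^4 .
\]
{\rm(ii)} If $X$ has distinct points, then $\Tr H(X)=dN$. If also $H(X)\ge-\delta$, then $H(X)\le d+(d-1)\delta$.
\end{lemma}

\begin{proof}
(i) We have $v\cdot H(X)v=|v|^2+\sum_{i<j}D^2g(x_i-x_j)[v_i-v_j,v_i-v_j]$. The derivative of this expression in the direction $w$ is bounded by
\[
C\ell\sum_{i<j}|x_i-x_j|^{-d-1}\big(|v_i|^2+|v_j|^2\big).
\]
Separation gives $\sum_{j\ne i}|x_i-x_j|^{-d-1}\le C$ throughout $Q$. Integrating along the segment from $X$ to $X'$ proves the first bound. The second follows in the same way from $|D^4g(x)|\le C|x|^{-d-2}$.

(ii) Each block $H_{ij}$ is symmetric, and $\Tr H_{ij}=d\,\delta_{ij}$ because $g$ is harmonic away from $0$. For $a<b$ let $J_{ab}$ be the $d\times d$ matrix with entry $1$ at $(a,b)$, entry $-1$ at $(b,a)$, and zeros elsewhere. Every symmetric $M$ satisfies $\sum_{a<b}J_{ab}MJ_{ab}^\top=(\Tr M)I-M$. Applying this to each block gives
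\[
dI-H=\sum_{a<b}(I_N\otimes J_{ab})\,H\,(I_N\otimes J_{ab})^\top\ge-\delta(d-1)I.\qedhere
\]
\end{proof}

For a Bravais lattice, part (ii) corresponds to Kohn's sum rule, with $\sqrt d$ the plasma frequency. The matrix identity is the one behind the Werner--Holevo channel \cite{WH}.

For the upper bound we must truncate the Gaussian so that every particle stays near its site. This event has exponentially small probability as $N\to\infty$, so the truncation is not a small perturbation. We control it by log-concavity.

\begin{lemma}\label{lem:upper}
Let $m\in\X_N$, $\eps\le\eps_0$ and $\ell=\eps^{1/3}$. For either statistics there is a state $\Psi$, supported in $Q(m,\ell)$ and its images under permutations of the particles, such that
\[
\En(\Psi)\le U(m)+\eps Z(m)+CN\eps^{4/3}.
\]
\end{lemma}

\begin{proof}
For small $\eps$, all pair distances in $Q(m,\ell)$ exceed $\frac12$. Write $A=A(m)$. Let $\Phi(m+w)$ be the normalized positive multiple of $\chi(w)\exp(-w\cdot Aw/2\eps)$. Inside the cell write $\Phi=e^{-S}$, so that
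\[
D^2S=\frac A\eps+\frac{\pi^2}{4\ell^2}\operatorname{diag}\Big(\sec^2\frac{\pi w^n}{2\ell}\Big).
\]

The field $\Phi^2\nabla S=-\Phi\nabla\Phi$ vanishes on the boundary of the cell. Integrating its divergence gives $\int|\nabla\Phi|^2=\frac12\E^\Phi\Delta S$. By Pr\'ekopa's theorem, the density of $w^n$ has the form $h(s)\cos^2(\pi s/2\ell)$ on $[-\ell,\ell]$, with $h$ even and log-concave. Both factors are nonincreasing in $|s|$, so Chebyshev's integral inequality gives
\[
\E^\Phi\sec^2\frac{\pi w^n}{2\ell}=\int_{-\ell}^\ell h(s)\,ds\le2\int_{-\ell}^\ell h(s)\cos^2\frac{\pi s}{2\ell}\,ds=2 .
\]
The kinetic energy is therefore at most $\frac\eps4\Tr A+CN\eps^2/\ell^2$.

The law of $w$ is even, so the linear and cubic terms in the Taylor expansion of $U$ have mean zero. By the Brascamp--Lieb inequality, the covariance of $w$ is at most $(2A/\eps+\pi^2/2\ell^2)^{-1}$. Using $H(m)\le A^2$ and Lemma \ref{lem:hess}(i), we obtain
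\[
\E^\Phi U\le U(m)+\frac12\E^\Phi|Aw|^2+CN\ell^4\le U(m)+\frac\eps4\Tr A+CN\ell^4 .
\]
Thus $\Phi$ satisfies the required bound. The $N!$ permuted cells are disjoint. We may therefore symmetrize or antisymmetrize $\Phi$, and put all particles in one spin state, without changing the energy.
\end{proof}

We will need the lower bound for slightly perturbed potentials.

\begin{definition}
A Borel function $V:\R^{dN}\to\R$ is \emph{$K$-regular} if
\begin{itemize}
\item[(a)] moving one particle, by any distance, changes $V$ by at most $K$;
\item[(b)] on the open set where all pair distances exceed $\frac12$, $V$ is $C^2$, with $|\nabla_{x_i}V|\le K$ for all $i$ and $\|D^2V\|\le K$.
\end{itemize}
\end{definition}

By (a), such a function is bounded. The following lemma is the central step. Its first half adapts an unpublished separation argument of Lieb for classical minimizers; see \cite{RS,Lew22}.

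\begin{lemma}\label{lem:stable}
Let $V$ be $K$-regular, and let $\ell,\eps\ge0$ satisfy $\ell+K\eps\le c$. Let $\nu$ be a probability measure on a cell $Q$ of size $\ell$, with $\int U\,d\nu<\infty$. Suppose that
\begin{equation}\label{eq:translates}
\R^{dN}\ni v\mapsto\int(U+\eps V)(X+v)\,d\nu(X)
\end{equation}
is minimal at $v=0$. Then $Q\subset\X_N$, and for all $X\in Q$,
\[
-C(\ell+K\eps)\le H(X)\le d+C(\ell+K\eps).
\]
Here $c$ and $C$ depend only on $d$.
\end{lemma}

\begin{proof}
Let $v$ move only particle $i$, by a uniformly distributed unit vector. By Newton's theorem, the mean of $U(X+v)$ is
\[
U(X)+\frac12-\sum_{j\ne i}\big(g(x_i-x_j)-g(1)\big)_+ .
\]
Minimality thus gives $\int(g(x_i-x_j)-g(1))_+\,d\nu\le\frac12+K\eps$ for each $j\ne i$. So some $X\in Q$ satisfies
\begin{equation}\label{eq:bernoulli}
|x_i-x_j|^{2-d}\le1+(d-2)\big(\tfrac12+K\eps\big)\le\big(\tfrac32+K\eps\big)^{d-2}.
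\end{equation}
Consequently every $X\in Q$ has $|x_i-x_j|\ge(\frac32+K\eps)^{-1}-4\sqrt d\,\ell$. This is at least $\frac35$ if $c$ is small.

The function \eqref{eq:translates} is now $C^2$ near $0$, and its Hessian at $0$ is nonnegative. Hence $\int H\,d\nu\ge-K\eps$. By Lemma \ref{lem:hess}(i), $\|H(X)-\int H\,d\nu\|\le C\ell$ on $Q$. This proves the lower bound, and Lemma \ref{lem:hess}(ii) gives the upper bound.
\end{proof}

\begin{lemma}\label{lem:lower}
For each $K$ there are $C,\eps_0>0$ with the following property. If $V$ is $K$-regular and $\eps\le\eps_0$, then there is $m\in\X_N$ such that every state $\Psi$ satisfies
\[
\En(\Psi)+\eps\,\E^\Psi V\ge U(m)+\eps Z(m)+\eps V(m)-CN\eps^{6/5}.
\]
\end{lemma}

\begin{proof}
Regard the left side as a quadratic form $\mathcal Q(\Psi)$. It is a sum over spin components, so it suffices to treat scalar $\Psi$. Set $\ell=\eps^{2/5}$.

\textbf{Step 1: localization.} Let $\lambda$ be the infimum of $\mathcal Q$ over all scalar states which vanish outside some cell of size $\ell$. The centre of the cell is free, and no symmetry is imposed. Put $\Psi_Y=\chi(\cdot-Y)\Psi$. From \eqref{eq:chi} and $\int\chi\nabla\chi=0$ we get the usual IMS localization formula
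\[
\int\|\Psi_Y\|_{L^2}^2\,dY=1,\qquad \int\mathcal Q(\Psi_Y)\,dY=\mathcal Q(\Psi)+\frac{\pi^2dN\eps^2}{8\ell^2}.
\]
Hence $\mathcal Q(\Psi)\ge\lambda-CN\eps^{6/5}$.

\textbf{Step 2: the best localized state.} The infimum $\lambda$ is attained. Indeed, $U+\eps V$ is bounded below and tends to infinity with $|X|$. Along a sequence approaching the infimum, the centres of the cells and the $H^1$ norms are therefore bounded. Rellich's theorem, Fatou's lemma and weak lower semicontinuity produce a minimizer $\Phi$, supported in a cell $Q$ of size $\ell$.

Every translate of $\Phi$ is a competitor with the same kinetic energy. So Lemma \ref{lem:stable} applies to $\nu=|\Phi|^2dX$. Let $m=\E^\Phi X$, which lies in $Q$. Then $m\in\X_N$ and $H(m)\ge A^2-C\ell$, where $A=A(m)$.

\textbf{Step 3: comparison with a Gaussian.} Put $w=X-m$. Then $\E^\Phi w=0$, and $|w|^2\le CN\ell^2$ on $Q$. Taylor's formula and Lemma \ref{lem:hess}(i) give
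\[
\E^\Phi U\ge U(m)+\frac12\E^\Phi|Aw|^2-CN\ell^3,\qquad \E^\Phi V\ge V(m)-CN\ell .
\]
An integration by parts gives
\[
\|\eps\nabla\Phi+Aw\,\Phi\|_{L^2}^2=\eps^2\|\nabla\Phi\|_{L^2}^2+\E^\Phi|Aw|^2-\eps\Tr A .
\]
Combining these relations,
\begin{equation}\label{eq:split}
\mathcal Q(\Phi)\ge U(m)+\eps Z(m)+\eps V(m)+\frac12\|\eps\nabla\Phi+Aw\,\Phi\|_{L^2}^2-CN\eps^{6/5}.
\end{equation}
Since $\lambda=\mathcal Q(\Phi)$, the lemma follows.
\end{proof}

For $\Phi\ge0$ and $A>0$, the square in \eqref{eq:split} is a multiple of the Fisher information of $\nu$ relative to $\mathcal N(m,\frac\eps2A^{-1})$. It plays the role of the local relative entropy in \cite{LSW}, and we use it in Section \ref{ssec:normal}.

\begin{proof}[Proof of Theorem \ref{thm:finite}]
The minimum exists because $U+\eps Z$ is continuous and coercive on the closed set $\X_N$. Apply Lemma \ref{lem:upper}, and Lemma \ref{lem:lower} with $V=0$.
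\end{proof}

\section{Approximation in the Thermodynamic Limit}\label{sec:limit}

We first define the zero-point energy of a classical ground state. Since $D^2g$ is not absolutely summable over an infinite configuration, we screen the interaction. For $\omega\in\Omega$ let $H_T(\omega)$ act on $\ell^2(\omega;\R^d)$ by
\[
(H_T(\omega)v)_x=\sum_{y\in\omega\setminus\{x\}}D^2u_T(x-y)(v_x-v_y).
\]
This operator is symmetric, and its norm is bounded by a constant depending only on $T$ and $d$. For a probability measure $P$ on $\Omega$, define a probability measure $\mu_P^T$ on $\R$ by
\[
\int\phi\,d\mu_P^T=\frac1d\int\Tr\big[\phi(H_T(\omega))\big]_{00}\,dP(\omega).
\]
Let $\beta_P^T$ be the law under $P$ of the $d\times d$ matrix $[\sqrt{H_T(\omega)_+}\,]_{00}$. For $X\in\X_N$, the unscreened counterparts are the empirical distribution $\mu_X$ of the $dN$ eigenvalues of $H(X)$, and $\beta_X=\frac1N\sum_i\delta_{A(X)_{ii}}$.

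\begin{proposition}\label{prop:dos}
For $P\in\G$, the limits $\mu_P=\lim_{T\to\infty}\mu_P^T$ and $\beta_P=\lim_{T\to\infty}\beta_P^T$ exist in $W_2$ and depend continuously on $P$. Every minimizing sequence with limit $P$ satisfies $\mu_{X^k}\to\mu_P$ and $\beta_{X^k}\to\beta_P$ in $W_2$. The measure $\mu_P$ has mean $1$ and is supported in $[0,d]$.
\end{proposition}

Thus $\mu_P$ is the distribution of the squared vibration frequencies of $P$. We define
\begin{equation}\label{eq:e1}
F_0(P)=\frac d2\int\sqrt\lambda\,d\mu_P(\lambda),\qquad e_1=\min_{P\in\G}F_0(P).
\end{equation}
The minimum exists because $F_0$ is continuous on the compact set $\G$. Along a minimizing sequence with limit $P$, the proposition gives
\begin{equation}\label{eq:Zconv}
\lim_k\frac{Z(X^k)}{N_k}=F_0(P)=\frac12\int\Tr M\,d\beta_P(M).
\end{equation}

Consider now the rescaled energy
\[
F_\eps(\Psi)=\frac1\eps\Big(\frac{\En(\Psi)}N-e_0\Big).
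\]
Its $\Gamma$-limit is $F_0$ on $\G$ and $+\infty$ elsewhere, in the following sense: the minimum values converge after any continuous perturbation.

\begin{theorem}\label{thm:gamma}
For $\Theta\in C(\M)$ let
\[
I_\eps(\Theta)=\liminf_{N\to\infty}\ \inf_{\Psi\in\mathcal A_N}\big\{F_\eps(\Psi)+\E^\Psi\Theta(P_X)\big\}.
\]
Then
\[
\lim_{\eps\downarrow0}I_\eps(\Theta)=\min_{P\in\G}\big(F_0(P)+\Theta(P)\big).
\]
\end{theorem}

A \emph{ground state sequence} at $\eps$ is a sequence $\Psi_k^\eps\in\mathcal A_{N_k}$ with $N_k\to\infty$ and $\En(\Psi^\eps_k)/N_k\to e(\eps)$. Fix one for each small $\eps$. Let $\G_*$ be the set of minimizers of $F_0$ in $\G$.

\begin{corollary}[Wigner's expansion]\label{cor:main}
For every $d\ge3$, either statistics and any spin,
\[
e(\eps)=e_0+e_1\eps+o(\eps),\qquad\text{and}\qquad e(\eps)\le e_0+e_1\eps+C\eps^{4/3}\quad\text{for }\eps\le\eps_0 .
\]
Moreover,
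\[
\lim_{\eps\downarrow0}\limsup_k\E^{\Psi_k^\eps}\dist(P_X,\G_*)=0,\qquad
\lim_{\eps\downarrow0}\limsup_k\Big|\frac{\eps}{N_k}\|\nabla\Psi_k^\eps\|_{L^2}^2-e_1\Big|=0 .
\]
\end{corollary}

The last relation says that half of the correction $e_1\eps$ is kinetic energy. We prepare the proofs with three lemmas. When working along a sequence we often drop the index $k$.

\begin{lemma}\label{lem:apriori}
A minimizing sequence with limit $P$ has the following properties.
\begin{itemize}
\item[\rm(i)] All but $o(N)$ of its points lie in $B(0,L-\sqrt L)$.
\item[\rm(ii)] For large $k$ and all $T\ge2$, $q_X(T)\le C/T$, where $C$ depends only on $d$.
\item[\rm(iii)] For every even Schwartz function $f$, $\ q_X[f]\to\int\sum_{x\in\omega}f(x)\,dP(\omega)-\rho\int f$.
\end{itemize}
\end{lemma}

\begin{proof}
Eventually $U(X)\le N$. Then \eqref{eq:ewald} and \eqref{eq:minorant} give $\frac1N\sum_i\zeta_L(x_i)+\int_1^\infty q_X\le C$. Monotonicity of $q_X$ yields (ii). The bound on $\zeta_L$ shows that at most $CN/L$ points have $|x_i|>L+\sqrt L$. By separation, at most $CN/\sqrt L$ points lie within $\sqrt L$ of $\partial B$. This proves (i).

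By (i), $\frac1N\sum_if*\one_B(x_i)\to\int f$. Also $\frac\rho N\iint_{B\times B}f(x-y)\to\int f$. Finally, $\frac1N\sum_{i,j}f(x_i-x_j)$ is the $P_X$-integral of the continuous function $\omega\mapsto\sum_{x\in\omega}f(x)$. Expanding $q_X[f]$ gives (iii).
\end{proof}

A \emph{polynomial on $\Omega$} is a polynomial in finitely many sums $\sum_{x\in\omega}h(x)$ with $h\in C_c^\infty$. A \emph{polynomial on $\M$} is a polynomial in finitely many integrals $\int f\,dP$, each $f$ being a polynomial on $\Omega$. By the Stone--Weierstrass theorem these classes are dense in $C(\Omega)$ and $C(\M)$.

\begin{lemma}\label{lem:poly}
{\rm(i)} If $\Theta$ is a polynomial on $\M$, then $X\mapsto N\Theta(P_X)$ is $K$-regular with $K$ independent of $N$.

{\rm(ii)} Let $X^k,\tilde X^k\in\X_{N_k}$, and suppose that $|x_i^k-\tilde x_i^k|\le\delta_k\to0$ for all but $o(N_k)$ indices $i$. If $P_{X^k}\to P$, then $P_{\tilde X^k}\to P$.
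\end{lemma}

\begin{proof}
For a polynomial $f$ on $\Omega$ put $V_f(X)=\sum_{x\in X^\circ}f(X^\circ-x)$. Each term is bounded and depends only on the points of $X^\circ$ within a fixed distance of $x$. Moving one particle changes $X^\circ$ only in two balls of radius $\frac12$. Since $X^\circ$ is $\frac12$-separated, this affects a bounded number of terms.

Where all pair distances exceed $\frac12$, each term is a smooth function of a bounded number of particles, with bounded derivatives. Each particle enters a bounded number of terms. Hence $V_f$ is $C$-regular.

Now $N\Theta(P_X)=N\phi(V_{f_1}/N,\dots,V_{f_n}/N)$ for a polynomial $\phi$, and the arguments of $\phi$ are bounded. Part (i) follows from the chain rule and the bound $\|N^{-1}\nabla V_{f_a}\otimes\nabla V_{f_b}\|\le C$. In (ii), the exceptional particles affect $o(N_k)$ terms of $V_f$, and every other term changes by $O(\delta_k)$. So $\int f\,dP_{X^k}-\int f\,dP_{\tilde X^k}\to0$.
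\end{proof}

The next lemma deals with the Dirichlet boundary condition.

\begin{lemma}\label{lem:confine}
Any minimizing sequence with limit $P$ can be replaced by one with the same particle numbers and the same limit, such that $|x_i|\le L-1$ for all $i$ and all large $k$.
\end{lemma}

\begin{proof}
Fix $N-1$ points $x_j$, and let $\phi(z)=\frac12|z|^2+\sum_jg(z-x_j)$. We claim that for large $N$ there is $z$ with
\begin{equation}\label{eq:reloc}
|z|\le L-1,\qquad\min_j|z-x_j|\ge\tfrac35,\qquad\phi(z)\le\min\phi+C .
\end{equation}
Put $R=L-8$. For $\tau\in\{0,\frac13\}$ define $r_\tau$ by $(1+\tau)r_\tau^d=N-1+\tau R^d$. Then $R\le r_\tau\le L$ and $r_{1/3}=L-2+o(1)$. For $|z|\ge r_\tau$,
\[
\phi(z)+\tau\zeta_R(z)=(1+\tau)\Big(\frac12|z|^2+r_\tau^dg(z)\Big)+b(z)+\text{const},\qquad b(z)=\sum_j\big(g(z-x_j)-g(z)\big).
\]
The first term is radial and increasing in this region. The function $b$ is superharmonic away from $0$ and tends to $0$ at infinity. By Newton's theorem its mean over $|z|=r_\tau$ is nonpositive. By the minimum principle, its minimum over $|z|\ge r_\tau$ is attained on that sphere. Hence $\phi+\tau\zeta_R$ has a global minimizer $z_\tau$ with $|z_\tau|\le r_\tau$.

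Take $z=z_{1/3}$. Then $|z|\le L-1$ and $\phi(z)\le\phi(z_0)+\frac13\zeta_R(z_0)\le\min\phi+C$. Since $\Delta\zeta_R\le d$, averaging $\frac12|\cdot|^2+\frac13\zeta_R$ over the unit sphere about $z$ increases it by at most $\frac23$. Minimality gives $g(z-x_j)-g(1)\le\frac23$, and so $|z-x_j|\ge\frac35$ as in \eqref{eq:bernoulli}. This proves \eqref{eq:reloc}.

By Lemma \ref{lem:apriori}(i), only $o(N)$ particles have $|x_i|>L-1$. Relocate them one at a time using \eqref{eq:reloc}. The configuration stays in $\X_N$, and $U$ increases by at most $o(N)$. By the definition of $e_0$ the new sequence is minimizing. By Lemma \ref{lem:poly}(ii) its limit is $P$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dos}]
Fix a minimizing sequence with limit $P$, and let $T\ge2$. Write $H=H(X)$, and let $H_T$ be the screened matrix of the finite configuration $X$.

\textbf{Step 1: screening.} We show that, with $C$ depending only on $d$,
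\begin{equation}\label{eq:HS}
\limsup_k\frac1N|H-H_T|^2\le\frac CT .
\end{equation}
Since $p_T*D^2\zeta_L=I+\rho D^2g_T*\one_B$, the blocks of the difference are
\[
(H-H_T)_{ij}=-D^2g_T(x_i-x_j)+\delta_{ij}\big(D^2g_T*\sigma(x_i)+p_T*D^2\zeta_L(x_i)\big).
\]
By scaling, $|D^2g_T(x)|\le C(\sqrt T+|x|)^{-d}$. Separation then gives $\sum_{i,j}|D^2g_T(x_i-x_j)|^2\le CNT^{-d/2}$.

For the second term write $g_T=p_{T/2}*g_{T/2}$, and note that $\sum_ip_{T/2}(x_i-y)\le C$ for all $y$. Jensen's inequality, Plancherel's theorem and Lemma \ref{lem:apriori}(ii) give
\[
\sum_i|D^2g_T*\sigma(x_i)|^2\le C\|D^2g_{T/2}*\sigma\|_{L^2}^2=C\kappa^2\|p_{T/2}*\sigma\|_{L^2}^2\le \frac{CN}T .
\]
Finally, $\sum_i|p_T*D^2\zeta_L(x_i)|^2\le C\sum_ip_T*\one_{B^c}(x_i)=o(N)$ by Lemma \ref{lem:apriori}(i). This proves \eqref{eq:HS}.

\textbf{Step 2: convergence.} The eigenvalue distribution of $H_T$ is $\mu_{P_X}^T$. The map $M\mapsto M_+$ is the projection onto a convex cone, so it is $1$-Lipschitz in the Frobenius norm. The Hoffman--Wielandt and Powers--St{\o}rmer inequalities therefore give
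\[
W_2(\mu_X,\mu^T_{P_X})^2\le\frac{|H-H_T|^2}{dN},\qquad
W_2(\beta_X,\beta^T_{P_X})^2\le\frac{\|H_+-(H_T)_+\|_1}N\le\sqrt{\frac dN}\,|H-H_T| .
\]
For fixed $T$ and $n$, the block $[H_T(\omega)^n]_{00}$ is continuous in $\omega$: the series defining it converges uniformly on $\Omega$, because $D^2u_T$ has Gaussian decay. By the Weierstrass theorem, $[\phi(H_T(\omega))]_{00}$ is continuous for every continuous $\phi$. Thus $\mu_P^T$ and $\beta_P^T$ are $W_2$-continuous in $P$. Together with \eqref{eq:HS}, this gives
\[
\limsup_kW_2(\mu_{X^k},\mu_P^T)\le CT^{-1/2},\qquad\limsup_kW_2(\beta_{X^k},\beta_P^T)\le CT^{-1/4}.
\]
By the triangle inequality, $\mu_P^T$ and $\beta_P^T$ are Cauchy as $T\to\infty$, uniformly in $P\in\G$. Their limits therefore exist and are continuous on $\G$, and they are also the limits of $\mu_{X^k}$ and $\beta_{X^k}$.

\textbf{Step 3: mean and support.} Each $\mu_{X^k}$ has mean $1$ by Lemma \ref{lem:hess}(ii), hence so does $\mu_P$. For the support we perturb the sequence, in the manner of Ekeland's variational principle. The numbers $\eta_k=(U(X^k)-\min U_{N_k})/N_k$ tend to $0$. Put
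\[
\eps_k=\sqrt{\eta_k}+\frac1k,\qquad V(X)=\sum_i\frac{|x_i-x_i^k|^2}{1+|x_i-x_i^k|^2},
\]
and let $\tilde X^k$ minimize $U+\eps_kV$ on $\R^{dN_k}$. Comparison with $X^k$ gives $U(\tilde X^k)\le U(X^k)$ and $V(\tilde X^k)\le N_k\eta_k/\eps_k=o(N_k)$.

The function $V$ is $C$-regular. Lemma \ref{lem:stable}, with $\ell=0$ and a Dirac mass, shows that for large $k$ we have $\tilde X^k\in\X_{N_k}$ and $-C\eps_k\le H(\tilde X^k)\le d+C\eps_k$. By Lemma \ref{lem:poly}(ii), $\tilde X^k$ is a minimizing sequence with limit $P$. Step 2 now shows that $\mu_P$ is supported in $[0,d]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gamma}]
Both $I_\eps(\Theta)$ and its claimed limit are $1$-Lipschitz in $\Theta$ for the supremum norm. We may therefore assume that $\Theta$ is a polynomial.

\emph{Upper bound.} Let $P\in\G$. Apply Lemma \ref{lem:upper} to a minimizing sequence $X^k$ given by Lemma \ref{lem:confine}. For small $\eps$ the resulting states belong to $\mathcal A_{N_k}$. On their supports, $|\Theta(P_X)-\Theta(P_{X^k})|\le C\eps^{1/3}$ by Lemma \ref{lem:poly}(i). Letting $k\to\infty$ and using \eqref{eq:Zconv}, we get
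\begin{equation}\label{eq:limsup}
I_\eps(\Theta)\le F_0(P)+\Theta(P)+C\eps^{1/3}.
\end{equation}

\emph{Lower bound.} Note first that $I_\eps(\Theta)\ge\min\Theta$, because $\En\ge\min U$. Let $\eps_k\to0$. Choose $N_k\ge k$ such that the infimum in the definition of $I_{\eps_k}(\Theta)$ is at most $I_{\eps_k}(\Theta)+1/k$, and such that $\min U_{N_k}/N_k\ge e_0-\eps_k/k$. Lemma \ref{lem:lower}, with $V=N_k\Theta(P_X)$, provides $m^k\in\X_{N_k}$ with
\begin{equation}\label{eq:liminf}
I_{\eps_k}(\Theta)+\frac1k\ge\frac1{\eps_k}\Big(\frac{U(m^k)}{N_k}-e_0\Big)+\frac{Z(m^k)}{N_k}+\Theta(P_{m^k})-C\eps_k^{1/5}.
\end{equation}
The first term on the right is at least $-1/k$. It is also bounded above, by \eqref{eq:limsup} and $Z\ge0$. So $m^k$ is a minimizing sequence. Along a subsequence it has a limit $P\in\G$, and by \eqref{eq:Zconv} the lower limit of the right side is then at least $F_0(P)+\Theta(P)$. Since the sequence $\eps_k$ was arbitrary, the theorem follows.
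\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
We have $I_\eps(0)=(e(\eps)-e_0)/\eps$. The first two claims thus follow from Theorem \ref{thm:gamma} and \eqref{eq:limsup}.

Extend $F_0$ to a continuous function on $\M$ with values in $[e_1,\infty)$, and put $\Theta=F_0-e_1+\dist(\cdot,\G)$. This function is continuous and nonnegative, and vanishes exactly on $\G_*$. By Theorem \ref{thm:gamma},
\[
\limsup_k\E^{\Psi_k^\eps}\Theta(P_X)\le I_\eps(0)-I_\eps(-\Theta)\longrightarrow e_1-e_1=0 .
\]
As $\M$ is compact, the third claim follows.

Finally, let $t$ be any limit point of $\eps N_k^{-1}\|\nabla\Psi_k^\eps\|_{L^2}^2$. Using $\Psi_k^\eps$ as trial states at the parameter $s\eps$ gives $e(s\eps)\le e(\eps)+\frac\eps2(s^2-1)t$. For each fixed $s>0$ we obtain $\frac12(s^2-1)t\ge(s-1)e_1-o(1)$ as $\eps\to0$. Let $s$ tend to $1$ from each side.
\end{proof}

\section{Applications to Momenta and Phonon Energies}\label{sec:app}

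\subsection{Asymptotic Normality}\label{ssec:normal}

The momentum of particle $j$ is $-i\eps\nabla_{x_j}$, and by Corollary \ref{cor:main} its root mean square is of order $\sqrt\eps$. After division by $\sqrt\eps$, the momentum of a uniformly chosen particle has the characteristic function
\[
\gamma_\Psi(\xi)=\frac1N\sum_j\langle\Psi,e^{D_j}\Psi\rangle,\qquad D_j=\sqrt\eps\,\xi\cdot\nabla_{x_j}.
\]
Here $e^{D_j}$ translates $x_j$ by $\sqrt\eps\,\xi$. We show that this law is asymptotically a mixture of the Gaussians $\mathcal N(0,M/2)$, where $M$ has law $\beta_P$ and $P$ is the selected classical ground state.

\begin{theorem}\label{thm:normal}
Fix $\xi\in\R^d$. Let $\Xi\in C(\M)$ be any real function with $\Xi(P)=\int e^{-\xi\cdot M\xi/4}\,d\beta_P(M)$ for $P\in\G$. Then
\[
\lim_{\eps\downarrow0}\limsup_k\big|\gamma_{\Psi_k^\eps}(\xi)-\E^{\Psi_k^\eps}\Xi(P_X)\big|=0 .
\]
\end{theorem}

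The proof uses the following extension of Lemma \ref{lem:lower}. For $m\in\X_N$ put $\Xi_m=\int e^{-\xi\cdot M\xi/4}\,d\beta_m(M)$.

\begin{lemma}\label{lem:stein}
In the setting of Lemma \ref{lem:lower}, let $\alpha\in\mathbb C$ with $|\alpha|\le1$. There is $m\in\X_N$ such that every state satisfies
\[
\En(\Psi)+\eps\,\E^\Psi V+\eps N\re\big[\alpha(\gamma_\Psi(\xi)-\Xi_m)\big]\ge U(m)+\eps Z(m)+\eps V(m)-\frac{\eps N}2|\alpha|^2|\xi|^2-CN\eps^{6/5}.
\]
\end{lemma}

\begin{proof}
In Steps 1 and 2 of the proof of Lemma \ref{lem:lower}, add to $\mathcal Q$ the quadratic form $\eps N\re[\alpha\gamma_\Psi(\xi)]$. Localization multiplies $\langle\Psi,e^{D_j}\Psi\rangle$ by
\[
\langle\chi,e^{D_j}\chi\rangle=1-\tfrac12\|\chi-e^{D_j}\chi\|_{L^2}^2=1+O(\eps/\ell^2),
\]
so the error in Step 1 is still $O(N\eps^{6/5})$. The added form is $L^2$-continuous and translation invariant, so Step 2 is unchanged. Step 3 then shows that the new minimizer $\Phi$ and its mean $m$ satisfy \eqref{eq:split}.

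It remains to compare $\gamma_\Phi(\xi)$ with $\Xi_m$, which we do by the characteristic function form of Stein's method. Set
\[
b_j=D_j+\eps^{-1/2}\xi\cdot(Aw)_j,\qquad a_j=\xi\cdot A_{jj}\xi\ge0,\qquad c_j(s)=\langle\Phi,e^{sD_j}\Phi\rangle .
\]
The translation $e^{sD_j}$ shifts the function $\eps^{-1/2}\xi\cdot(Aw)_j$ by $sa_j$. Hence
\[
2c_j'(s)+sa_jc_j(s)=\langle\Phi,e^{sD_j}b_j\Phi\rangle-\langle b_j\Phi,e^{sD_j}\Phi\rangle .
\]
The right side has modulus at most $2\|b_j\Phi\|_{L^2}$. Solving this equation with $c_j(0)=1$ gives $|c_j(1)-e^{-a_j/4}|\le\|b_j\Phi\|_{L^2}$. Put $R=\|\eps\nabla\Phi+Aw\,\Phi\|_{L^2}$. Summing over $j$ and using the Cauchy--Schwarz inequality,
\[
\eps N|\alpha|\,|\gamma_\Phi(\xi)-\Xi_m|\le|\alpha||\xi|\sqrt{\eps N}\,R\le\frac{R^2}2+\frac{\eps N}2|\alpha|^2|\xi|^2 .
\]
The term $R^2/2$ is absorbed by the square in \eqref{eq:split}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:normal}]
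Choose a polynomial $\Theta$ with $\sup|\Theta-\Xi|\le\eta$. Lemma \ref{lem:stein}, with $V=-N(\re\alpha)\Theta(P_X)$, gives
\begin{align*}
F_\eps(\Psi)+\re\big[\alpha\big(\gamma_\Psi(\xi)-\E^\Psi\Theta(P_X)\big)\big]
&\ge\frac1\eps\Big(\frac{U(m)}N-e_0\Big)+\frac{Z(m)}N\\
&\quad+(\re\alpha)\big(\Xi_m-\Theta(P_m)\big)-\frac12|\alpha|^2|\xi|^2-C\eps^{1/5}.
\end{align*}
Take $\Psi=\Psi_k^\eps$, and let $k\to\infty$ and then $\eps\to0$. Then $F_\eps(\Psi)\to e_1$. As after \eqref{eq:liminf}, we may pass to a diagonal sequence along which the first term on the right has nonnegative lower limit and the means $m$ form a minimizing sequence with a limit $P\in\G$. By Proposition \ref{prop:dos}, $Z(m)/N\to F_0(P)\ge e_1$ and $\Xi_m\to\Xi(P)$. Therefore
\[
\liminf_{\eps\downarrow0}\liminf_k\ \re\big[\alpha\big(\gamma_{\Psi_k^\eps}(\xi)-\E^{\Psi_k^\eps}\Xi(P_X)\big)\big]\ge-2|\alpha|\eta-\frac12|\alpha|^2|\xi|^2 .
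\]
Take $\alpha=\pm t$ and $\alpha=\pm it$, divide by $t$, and let $t,\eta\to0$.
\end{proof}

\subsection{The Value of the Coefficient}

Lemma \ref{lem:apriori}(iii) implies that for every $P\in\G$ and every even Schwartz function $f$ with $\hat f\ge0$,
\begin{equation}\label{eq:LP}
\int\sum_{x\in\omega\setminus\{0\}}f(x)\,dP(\omega)\ge\rho\int f-f(0).
\end{equation}
This is the linear programming bound (see \cite{CKMRV}), and we will use it twice.

\begin{theorem}\label{thm:bounds}
For every $d\ge3$ one has $\sqrt d/2\le e_1\le d/2$. For $d=3$,
\[
e_1\le\frac32\Big(1-\frac{3\pi}{32(1+\sqrt3)^2}\Big)<1.441 .
\]
\end{theorem}

\begin{proof}
On $[0,d]$,
\[
\frac{\lambda}{\sqrt d}\le\sqrt\lambda=\frac{1+\lambda}2-\frac{(\lambda-1)^2}{2(1+\sqrt\lambda)^2}\le\frac{1+\lambda}2-\frac{(\lambda-1)^2}{2(1+\sqrt d)^2}.
\]
Integrating against $\mu_P$, which has mean $1$, gives the general bounds. For $d=3$ it remains to show that $\mu_P$ has variance at least $3\pi/16$.

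In that case $\Tr H_{ii}=3$, so $|H_{ii}|^2\ge3$, while $|H_{ij}|^2=6|x_i-x_j|^{-6}$ for $i\ne j$. Passing to the limit along a minimizing sequence gives
\[
\int\lambda^2\,d\mu_P\ge1+2\int\sum_{x\in\omega\setminus\{0\}}|x|^{-6}\,dP(\omega).
\]
Define $s_0$ by $s_0^{3/2}=\rho\pi^{3/2}=3\sqrt\pi/4$. We have $2|x|^{-6}\ge\int_0^{s_0}s^2e^{-s|x|^2}ds$. Applying \eqref{eq:LP} to each Gaussian, the variance is at least
\[
\int_0^{s_0}s^2\big((s_0/s)^{3/2}-1\big)\,ds=\frac{s_0^3}3=\frac{3\pi}{16}.\qedhere
\]
\end{proof}

Let $\Lambda$ be a lattice of density $\rho$, and let $\Lambda^*=\{G:G\cdot x\in2\pi\mathbb Z\text{ for all }x\in\Lambda\}$. For $k\notin\Lambda^*$, the dynamical matrix of $\Lambda$ in Ewald's form is
\[
D_\Lambda(k)=\sum_{x\in\Lambda\setminus\{0\}}D^2u_1(x)(1-\cos k\cdot x)+d\sum_{G\in\Lambda^*}\frac{(k+G)^{\otimes2}}{|k+G|^2}e^{-|k+G|^2}-d\sum_{G\in\Lambda^*\setminus\{0\}}\frac{G^{\otimes2}}{|G|^2}e^{-|G|^2}.
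\]
We say that classical jellium \emph{crystallizes on $\Lambda$} if every $P\in\G$ is concentrated on orthogonal images of $\Lambda$.

\begin{proposition}\label{prop:lattice}
If classical jellium crystallizes on $\Lambda$, then
\begin{equation}\label{eq:phonon}
e_1=\frac1{2|\R^d/\Lambda^*|}\int_{\R^d/\Lambda^*}\Tr\sqrt{D_\Lambda(k)}\,dk .
\end{equation}
If in addition the point group of $\Lambda$ acts irreducibly on $\R^d$, then $\gamma_{\Psi_k^\eps}(\xi)\to\exp(-e_1|\xi|^2/2d)$ in the iterated limit of Theorem \ref{thm:normal}.
\end{proposition}

\begin{proof}
The operator $H_T(\Lambda)$ is a convolution with symbol $\sum_{x\ne0}D^2u_T(x)(1-\cos k\cdot x)$. By Poisson summation and $\kappa\rho=d$, this symbol minus its value at $T=1$ equals
\[
d\int_1^T\sum_{G\in\Lambda^*}\Big((k+G)^{\otimes2}e^{-t|k+G|^2}-G^{\otimes2}e^{-t|G|^2}\Big)\,dt .
\]
So the symbol converges to $D_\Lambda(k)$ for $k\notin\Lambda^*$. Orthogonal maps do not change the eigenvalues. Hence, for every $P\in\G$, $\mu_P$ is the law of a uniformly chosen eigenvalue of $D_\Lambda(k)$, with $k$ uniform on $\R^d/\Lambda^*$. This proves \eqref{eq:phonon}.

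The symmetric matrix $[\sqrt{H_T(\Lambda)_+}\,]_{00}$ commutes with the point group, so in the irreducible case it is scalar. By \eqref{eq:Zconv}, $\beta_P$ is then the Dirac mass at $(2e_1/d)I$. Apply Theorem \ref{thm:normal} with $\Xi$ constant.
\end{proof}

For the body-centred cubic lattice, \eqref{eq:phonon} is the zero-point energy evaluated numerically in \cite{CM,Carr}. In two higher dimensions the hypothesis can be verified.

\begin{theorem}\label{thm:824}
Let $d=8$ or $d=24$, and let $\Lambda$ be the $E_8$ or the Leech lattice, scaled to density $\rho$. Then classical jellium crystallizes on $\Lambda$. Consequently $e(\eps)=e_0+e_1\eps+o(\eps)$, with $e_0=\mathcal W(\Lambda)$ given by \eqref{eq:W} below and $e_1$ by \eqref{eq:phonon}. The same expansion holds if $e(\eps)$ is defined with an upper limit in \eqref{eq:e}.
\end{theorem}

We use the notation $\theta_\omega(t)=\sum_{x\in\omega\setminus\{0\}}p_t(x)$ and $\theta_P=\int\theta_\omega\,dP(\omega)$, and set
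\begin{equation}\label{eq:W}
\mathcal W(\Lambda)=\frac\kappa2\int_0^\infty\big(\theta_\Lambda(t)-\rho\big)\,dt .
\end{equation}
The essential input is due to Cohn, Kumar, Miller, Radchenko and Viazovska \cite{CKMRV}. For each of the two lattices and each $t>0$, they construct a radial Schwartz function $f$ such that
\begin{equation}\label{eq:magic}
f\le p_t\ \text{ on }\R^d\setminus\{0\},\qquad\hat f\ge0,\qquad\rho\int f-f(0)=\theta_\Lambda(t).
\end{equation}
Petrache and Serfaty \cite{PS} deduced from their work that these lattices minimize the classical jellium energy. We also need the equality case, for which we follow the uniqueness argument of Cohn and Elkies \cite{CE}. The next lemma is a standard lattice sum computation, included because our backgrounds are balls.

\begin{lemma}\label{lem:madelung}
For every lattice $\Lambda$ of density $\rho$, $\ \limsup_N\frac1N\min U_N\le\mathcal W(\Lambda)$.
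\end{lemma}

\begin{proof}
Let $B_R=B(0,R)$ and $X=(\Lambda+z)\cap B_R$, with $z$ uniform on $\R^d/\Lambda$. The number $n$ of points has mean $R^d$, and $|n^{1/d}-R|\le C$. Put $\varphi_R(x)=|B_R\cap(B_R+x)|/|B_R|$. By Jensen's inequality,
\[
\E\Big(\frac12|X|^2-c_dn^{1+2/d}\Big)\le-\frac{d}{d^2-4}R^{d+2}=-\frac{\rho R^d}2\int g\varphi_R .
\]
Adding the mean pair energy gives
\[
\frac{2\,\E U(X)}{R^d}\le\sum_{x\in\Lambda\setminus\{0\}}g(x)\varphi_R(x)-\rho\int g\varphi_R .
\]
Split $g=u_1+g_1$. By dominated convergence, the contribution of $u_1$ tends to $\kappa\int_0^1(\theta_\Lambda-\rho)\,dt$.

The function $\varphi_R$ is the characteristic function of the probability density $\nu_R=(2\pi)^{-d}|\hat\one_{B_R}|^2/|B_R|$. The decay of Bessel functions gives $\nu_R(\xi)\le CR^{-1}|\xi|^{-d-1}$. Since $g_1\varphi_R$ is continuous and compactly supported, with nonnegative Fourier transform, Poisson summation applies. The contribution of $g_1$ therefore equals
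\[
-g_1(0)+\rho\int S(\xi)\nu_R(\xi)\,d\xi,\qquad S(\xi)=\kappa\sum_{G\in\Lambda^*\setminus\{0\}}\frac{e^{-|G-\xi|^2}}{|G-\xi|^2}.
\]
The function $S$ is continuous near $0$, and its integrals over unit cubes are uniformly bounded. The bound on $\nu_R$ thus gives $\int S\nu_R\to S(0)$. Moreover $\rho S(0)-g_1(0)=\kappa\int_1^\infty(\theta_\Lambda-\rho)\,dt$, again by Poisson summation. So for some $z$ we have $U(X)\le R^d(\mathcal W(\Lambda)+o(1))$.

Finally, $\min U_n$ is nonincreasing in $n$. Indeed, adding a uniform point on the sphere of radius $n^{1/d}$ changes $U$ on average by at most
\[
\frac d{2(d-2)}n^{2/d}-c_d\big((n+1)^{1+2/d}-n^{1+2/d}\big)\le0 .
\]
Given $N$, take $R=N^{1/d}-C$, so that $n\le N$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:824}]
Let $P\in\G$. By \eqref{eq:LP} and \eqref{eq:magic}, $\theta_P\ge\theta_\Lambda$. Apply Fatou's lemma in \eqref{eq:ewald}, using \eqref{eq:minorant} and Lemma \ref{lem:apriori}(iii). With Lemma \ref{lem:madelung} this gives
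\[
e_0\ge\frac\kappa2\int_0^\infty(\theta_P-\rho)\,dt\ge\mathcal W(\Lambda)\ge\limsup_N\frac1N\min U_N\ge e_0 .
\]
Hence $\min U_N/N\to e_0=\mathcal W(\Lambda)$, and the continuous functions $\theta_P$ and $\theta_\Lambda$ coincide. By uniqueness of Laplace transforms,
\begin{equation}\label{eq:counts}
\int\#(\omega\cap B_r)\,dP(\omega)=\#(\Lambda\cap B_r)\qquad\text{for all }r>0 .
\end{equation}

In particular, almost surely every $x\in\omega$ has the length of a vector of $\Lambda$. The same holds for differences of points of $\omega$. To see this, let $b,h\ge0$ be continuous with compact support, where $h$ is radial and vanishes on $\Lambda$. For $X\in\X_N$, separation gives
\[
\int\sum_{x,y\in\omega}b(x)h(y-x)\,dP_X\le C_b\int\sum_{y\in\omega}h(y)\,dP_X .
\]
This inequality passes to the limit $P$, for which the right side vanishes.

Now rescale so that $\Lambda$ is unimodular. Almost surely, all squared distances in $\omega$ are even integers, and they differ from $2$ if $d=24$. Since $0\in\omega$, the set $\omega$ generates an even integral lattice $\Lambda'$. Such a lattice has density at most one, with equality only if it is unimodular of rank $d$. By \eqref{eq:counts} and the reverse Fatou lemma, $\omega$ has upper density one almost surely. So $\Lambda'$ is even and unimodular of rank $d$.

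Every $v\in\Lambda'$ is a difference of two points of $\omega$. Otherwise $\omega$ and $\omega+v$ would be disjoint subsets of $\Lambda'$, and $\omega$ would have upper density at most $\frac12$. So for $d=24$ the lattice $\Lambda'$ has no vector of squared length $2$. These properties characterize $E_8$ and the Leech lattice \cite{CS}, so $\Lambda'$ is an orthogonal image of $\Lambda$. Since $\omega\subset\Lambda'$, \eqref{eq:counts} forces $\omega=\Lambda'$ almost surely. This proves crystallization, and the expansion follows from Corollary \ref{cor:main} and Proposition \ref{prop:lattice}.

For the last claim, exact minimizers of $U_N$ form a minimizing sequence along all $N$, and $F_0$ is constant on $\G$. The proof of \eqref{eq:limsup} therefore applies to a subsequence of any sequence of particle numbers. It bounds the upper limit by $e_0+e_1\eps+C\eps^{4/3}$.
\end{proof}

\subsection{Comparison with Earlier Semiclassical Results}

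\begin{itemize}
\item \textbf{Number of particles.} The harmonic approximation of Simon \cite{Simon} and the $\Gamma$-limits of \cite{LSW} concern finitely many nondegenerate wells in a fixed dimension. Colombo, Di Marino and Stra \cite{CDS} allow degenerate zero sets. They identify $\frac12\int\Tr\sqrt{D^2V}$ as a $\Gamma$-limit using superpositions of truncated Gaussians, again in a fixed dimension. Their work and the upper bound of Lewin \cite{Lew18} address the Levy--Lieb functional for a fixed number of electrons. Here $N\to\infty$ is taken first.

\item \textbf{Assumptions.} Sj\"ostrand \cite{Sj} and Helffer and Sj\"ostrand \cite{HS} obtain semiclassical expansions uniformly in the dimension, to higher order than we do. They work with a single, uniformly nondegenerate well. We use neither uniqueness of the well nor a positive lower bound on the Hessian. The latter would fail even for a perfect crystal, because of its transverse acoustic modes.

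\item \textbf{Proof.} The usual argument locates the wells first and then localizes around them. We localize first and then minimize over the location. Separation and stability follow from this minimization, and the sum rule turns stability into an upper bound on the spectrum.
\end{itemize}

\section{Conclusions}\label{sec:concl}

We have shown that a truncated Gaussian, optimized over its mean and covariance, gives the energy per particle of low-density jellium up to $o(r_s^{-3/2})$. This proves the two-term expansion \eqref{eq:wigner}. The coefficient \eqref{eq:e1} has the structure found in \cite{LSW}: the Hessian fixes the fluctuations about each classical ground state, and their cost decides which ground states are selected.

Three questions remain. The first is the value of $e_1$ in three dimensions, which is now a problem about classical jellium alone. The second is the size of the remainder. It is expected to be of order $r_s^{-2}$ \cite{Carr}, whereas we obtain $O(r_s^{-5/3})$ from above and no rate from below. The third is long-range order at a fixed small density. Our selection result concerns local statistics as $r_s\to\infty$, and does not decide it.

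\begin{thebibliography}{99}

\bibitem{BL} H.~J. Brascamp and E.~H. Lieb, On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation, \emph{J. Funct. Anal.} 22 (1976), 366--389.

\bibitem{Carr} W.~J. Carr, Energy, specific heat, and magnetic properties of the low-density electron gas, \emph{Phys. Rev.} 122 (1961), 1437--1446.

\bibitem{CE} H. Cohn and N. Elkies, New upper bounds on sphere packings I, \emph{Ann. of Math.} 157 (2003), 689--714.

\bibitem{CKMRV} H. Cohn, A. Kumar, S.~D. Miller, D. Radchenko and M. Viazovska, Universal optimality of the $E_8$ and Leech lattices and interpolation formulas, \emph{Ann. of Math.} 196 (2022), 983--1082.

\bibitem{CM} R.~A. Coldwell-Horsfall and A.~A. Maradudin, Zero-point energy of an electron lattice, \emph{J. Math. Phys.} 1 (1960), 395--404.

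\bibitem{CDS} M. Colombo, S. Di Marino and F. Stra, First order expansion in the semiclassical limit of the Levy--Lieb functional, arXiv:2106.06282.

\bibitem{CS} J.~H. Conway and N.~J.~A. Sloane, \emph{Sphere Packings, Lattices and Groups}, 3rd ed., Springer, 1999.

\bibitem{Cs} M.~A. Csirik, Equality of the Jellium and the Uniform Electron Gas energies, arXiv:2610.20910.

\bibitem{GS} G.~M. Graf and J.~P. Solovej, A correlation estimate with applications to quantum systems with Coulomb interactions, \emph{Rev. Math. Phys.} 6 (1994), 977--997.

\bibitem{HS} B. Helffer and J. Sj\"ostrand, Semiclassical expansions of the thermodynamic limit for a Schr\"odinger equation. The one well case, \emph{Ast\'erisque} 210 (1992), 135--181.

\bibitem{HW} A.~J. Hoffman and H.~W. Wielandt, The variation of the spectrum of a normal matrix, \emph{Duke Math. J.} 20 (1953), 37--39.

\bibitem{Lew18} M. Lewin, Semi-classical limit of the Levy--Lieb functional in Density Functional Theory, \emph{C. R. Math.} 356 (2018), 449--455.

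\bibitem{Lew22} M. Lewin, Coulomb and Riesz gases: the known and the unknown, \emph{J. Math. Phys.} 63 (2022), 061101.

\bibitem{LLS1} M. Lewin, E.~H. Lieb and R. Seiringer, Statistical mechanics of the uniform electron gas, \emph{J. \'Ec. polytech. Math.} 5 (2018), 79--116.

\bibitem{LLS2} M. Lewin, E.~H. Lieb and R. Seiringer, The local density approximation in density functional theory, \emph{Pure Appl. Anal.} 2 (2020), 35--73.

\bibitem{LN} E.~H. Lieb and H. Narnhofer, The thermodynamic limit for jellium, \emph{J. Stat. Phys.} 12 (1975), 291--310.

\bibitem{LSW} Y. Lu, A. Stuart and H. Weber, Gaussian approximations for probability measures on $\R^d$, \emph{SIAM/ASA J. Uncertain. Quantif.} 5 (2017), 1136--1165.

\bibitem{PW} J.~P. Perdew and Y. Wang, Accurate and simple analytic representation of the electron-gas correlation energy, \emph{Phys. Rev. B} 45 (1992), 13244--13249.

\bibitem{PS} M. Petrache and S. Serfaty, Crystallization for Coulomb and Riesz interactions as a consequence of the Cohn--Kumar conjecture, \emph{Proc. Amer. Math. Soc.} 148 (2020), 3047--3057.

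\bibitem{PoSt} R.~T. Powers and E. St{\o}rmer, Free states of the canonical anticommutation relations, \emph{Comm. Math. Phys.} 16 (1970), 1--33.

\bibitem{RS} N. Rougerie and S. Serfaty, Higher-dimensional Coulomb gases and renormalized energy functionals, \emph{Comm. Pure Appl. Math.} 69 (2016), 519--605.

\bibitem{Simon} B. Simon, Semiclassical analysis of low lying eigenvalues I. Non-degenerate minima: asymptotic expansions, \emph{Ann. Inst. H. Poincar\'e Sect. A} 38 (1983), 295--308.

\bibitem{Sj} J. Sj\"ostrand, Potential wells in high dimensions I, \emph{Ann. Inst. H. Poincar\'e Phys. Th\'eor.} 58 (1993), 1--41.

\bibitem{WH} R.~F. Werner and A.~S. Holevo, Counterexample to an additivity conjecture for output purity of quantum channels, \emph{J. Math. Phys.} 43 (2002), 4353--4357.

\bibitem{W34} E. Wigner, On the interaction of electrons in metals, \emph{Phys. Rev.} 46 (1934), 1002--1011.

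\bibitem{W38} E. Wigner, Effects of the electron interaction on the energy levels of electrons in metals, \emph{Trans. Faraday Soc.} 34 (1938), 678--685.

\end{thebibliography}

\end{document}
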